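\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}{Fact}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pw}{pw}
\DeclareMathOperator{\lines}{lines}
\DeclareMathOperator{\cnf}{cnf}
\newcommand{\Lang}[1]{\textnormal{\textsc{#1}}}
\newcommand{\FF}{\mathbb{F}_2}
\let\phi\varphi

\title{The Price of Memory in Structure-Guided Automated Reasoning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Treewidth-aware encodings translate a problem into a propositional formula of small treewidth and leave the rest to a \Lang{sat} solver. An unsatisfiable formula with $N$ variables and treewidth $k$ can be refuted in $2^{O(k)}N$ steps with memory exponential in $k$, or in $N^{O(k)}$ steps with almost no memory. How much time does it cost to save memory?

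We settle this question for general resolution, the proof system behind clause-learning solvers, up to constant factors in the exponents. There are formulas of pathwidth at most $k$ on which every refutation that stores at most $2^{\varepsilon k}$ clauses at a time has length $2^{\Omega(k\log N)}$. The best previous bound was $2^{\Omega(k\log\log N/\log\log\log N)}$. We also obtain an exponential trade-off for superlinear memory: for every constant $c$, there are formulas of linear size that have refutations of polynomial length, while every refutation that stores at most $N^c$ clauses has length $2^{\Omega(N/\log^2N)}$.

Both results follow from a lifting theorem that turns the decision-tree depth of any bounded-occurrence $3$-\Lang{cnf} into a tight lower bound on the length of memory-bounded refutations. All bounds are unconditional.
\end{abstract}

\section{Introduction}

A convenient way to exploit the structure of a problem is to preserve it in a \Lang{sat} encoding. Bannach and Hecher~\cite{BH} showed that this is possible for all of monadic second-order logic: structures of bounded treewidth can be translated into formulas of bounded treewidth. They point to a practical benefit of this route, namely that solvers tend to handle such formulas well without running a dynamic program. The present article asks how far that hope can be justified.

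On an unsatisfiable input, a clause-learning solver produces a \emph{resolution refutation}. The \emph{length} of the refutation reflects the running time. Its \emph{space}, the largest number of clauses kept at once, reflects the memory. There are two classical ways to profit from small treewidth. The first eliminates variables along a tree decomposition.

\begin{fact}[see \cite{DR,AR}]\label{fact:dp}
An unsatisfiable \Lang{cnf} with $N$ variables and treewidth $k\geq1$ has a refutation of length and space $2^{O(k)}N$.
\end{fact}

The second branches on a balanced separator and recurses.

\begin{fact}[see \cite{Dar,AR}]\label{fact:rc}
Such a formula also has a refutation of length $N^{O(k)}$ and space $O(k\log N)$.
\end{fact}

Only the first bound is fixed-parameter tractable, but it requires tables of exponential size, whereas solvers continually delete learned clauses. Alekhnovich and Razborov~\cite{AR} asked whether the time of Fact~\ref{fact:dp} can be achieved with polynomial memory. Beame, Beck, and Impagliazzo~\cite{BBI} proved that resolution has to pay some price. Beck, Nordstr\"om, and Tang gave the following form of their bound.

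\begin{fact}[\cite{BBI,BNT}]\label{fact:bbi}
For $k\leq N^{1/4}$, there are \Lang{cnf}s of size $\Theta(N)$ and treewidth $O(k)$ whose refutations in space $S$ have length at least
$\big(2^{\Omega(k)}/S\big)^{\Omega(\log\log N/\log\log\log N)}$.
\end{fact}

The factor in the exponent is exponentially smaller than the factor $\log N$ in Fact~\ref{fact:rc}. It thus remained possible that a solver with a moderate clause database comes close to dynamic programming.

For an example of what is at stake, consider the chain
\[
\phi_{\mathrm{chain}}=(z_1)\wedge(z_1\to z_2)\wedge\dots\wedge(z_{n-1}\to z_n)\wedge(\neg z_n).
\]
We can refute it by a \emph{sweep} that remembers a single fact ``$z_i$ is true''. We can also use \emph{bisection}, with $\log n$ nested case distinctions. Now let every $z_i$ stand for the sum modulo two of $w$ bits. A single fact then consists of $2^{w-1}$ clauses, which the sweep has to store. Bisection stores almost nothing, but goes through about $2^{w\log n}$ cases. We will show, for a version of this example that has polynomial size, that there is no useful compromise between the two.

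\paragraph{Contribution I: The Optimal Bound for Treewidth}
Until the memory is exponential in the treewidth, the running time of Fact~\ref{fact:rc} cannot be improved.

\begin{theorem}[Treewidth Theorem]\label{thm:tw}
There is an $\varepsilon>0$ such that, for all $k\geq1/\varepsilon$ and $N\geq k^3$, there is an unsatisfiable $12$-\Lang{cnf} with at most $N$ variables, at most $N$ clauses, and pathwidth at most $k$ whose refutations in space at most $2^{\varepsilon k}$ all have length at least $N^{\varepsilon k}$.
\end{theorem}

Facts~\ref{fact:dp} and~\ref{fact:rc} show that both bounds are optimal up to the value of $\varepsilon$.

\begin{corollary}\label{cor:cdcl}
On these formulas, a clause-learning solver that keeps at most $2^{\varepsilon k}-O(1)$ learned clauses has to learn $N^{\varepsilon k-O(1)}$ clauses in total. This holds for every branching, restart, and deletion policy, even if a tree decomposition is given.
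\end{corollary}

Here a clause-learning solver is any procedure whose learned clauses follow by unit propagation from the input and the stored clauses.

\paragraph{Contribution II: Exponential Trade-offs for Superlinear Memory}
A solver can at least store its input, so the relevant space bounds exceed the size of the formula. In this regime, Fact~\ref{fact:bbi} turns polynomial length into slightly superpolynomial length. We show that the loss can be almost as large as that of exhaustive search.

\begin{theorem}[Exponential Trade-off Theorem]\label{thm:exp}
For every constant $c\geq1$ there is an infinite family of $12$-\Lang{cnf}s with $N$ variables and $O(N)$ clauses that have refutations of length $N^{O(c)}$, while every refutation in space at most $N^c$ has length $2^{\Omega(N/\log^2N)}$.
\end{theorem}

For comparison, every unsatisfiable formula has a refutation of length $2^{N+1}$ and space $N+2$.

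\paragraph{Contribution III: A Lifting Theorem for Length and Space}
Both theorems are instances of one result. We define an encoding $\phi\mapsto\phi^{[w]}$ that increases the size by a factor of $O(w^2)$ and the treewidth by a factor of $O(w)$. Let $\depth(\phi)$ be the number of variables one has to inspect, in the worst case, to find a falsified clause of $\phi$.

\begin{theorem}[Lifting Theorem]\label{thm:lift}
For every $\Delta$ there is an $\varepsilon>0$ with the following property. Let $\phi$ be an unsatisfiable $3$-\Lang{cnf} in which every variable occurs in at most $\Delta$ clauses, and let $d=\depth(\phi)\geq1/\varepsilon$ and $w\geq1/\varepsilon$. Then
\begin{enumerate}
\item every refutation of $\phi^{[w]}$ in space at most $2^{\varepsilon w}$ has length at least $2^{\varepsilon wd}$;
\item $\phi^{[w]}$ has a refutation of length $2^{O(wd)}$ and space $O(wd)$.
\end{enumerate}
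\end{theorem}

The second refutation is plain backtracking. Hence, on these formulas, a clause database of size $2^{\varepsilon w}$ saves at most a constant factor in the exponent.

The proof searches the \emph{time axis} of a refutation for a step at which the memory becomes false under a partially known assignment. This takes $O((\log T)/w)$ rounds for a refutation of length $T$, and each round looks for the first falsified clause in a short list. In $\phi^{[w]}$, the value of a variable of $\phi$ can be placed on any one of $w$ \emph{lines}. A switching argument shows that, for some placement, the search meets only a constant number of these lines per round on average. But the search cannot end before it has met $\Omega(d)$ of them.

\subsection{Related Work}
Allender et al.~\cite{ACLPT} conjectured that no algorithm solves \Lang{sat} in time $2^{O(k)}$ and space $2^{o(k)}$, up to polynomial factors. They, and later Pilipczuk and Wrochna~\cite{PW}, connected this question to open separations of complexity classes. Our results concern resolution only. Fine-grained bounds on the running time in Courcelle's Theorem were obtained by Lokshtanov et al.~\cite{LPSXZ}. Their lower bounds, like those of~\cite{BH}, assume the exponential-time hypothesis, whose recent refutation and possible replacements are discussed in~\cite{MIT}. Upper bounds on resolution length for variants of incidence treewidth are given in~\cite{CL}.

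Ben-Sasson and Nordstr\"om~\cite{BN} proved strong length--space trade-offs, including exponential ones, for sublinear space. For superlinear space, Fact~\ref{fact:bbi} is the strongest bound for general resolution that we know of. It also holds for polynomial calculus~\cite{BNT}, which we do not treat. Trade-offs of a similar flavor for width and depth appear in~\cite{Raz16,RFJNP,GMRS}.

Our proof builds on several known ideas. Dividing a refutation recursively into epochs, and removing wide clauses by a random restriction of doubled variables, are used in~\cite{BBI,BNT}. The final count follows Razborov's encoding proof~\cite{Raz95} of H\aa stad's switching lemma~\cite{Has86}. Restrictions that leave paths in a grid are used by H\aa stad~\cite{Has21}. Multiplying additively shared bits is the basis of the private circuits of Ishai, Sahai, and Wagner~\cite{ISW}, and lifting decision-tree depth goes back to Raz and McKenzie~\cite{RM}. The new ingredients are the search by first falsified clauses and the re-routing argument that analyzes it. The latter works even when all input clauses fit into memory.

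\subsection{Structure of this Article}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:enc} presents the encoding and its upper bounds, and Section~\ref{sec:lb} proves the Lifting Theorem. We derive the two trade-offs in Section~\ref{sec:apps} and close with an overview and open problems.

\section{Preliminaries: Background in Proof Complexity}\label{sec:prelim}

A clause is a set of literals, and a $q$-\Lang{cnf} is a set of non-empty clauses with at most $q$ literals each. We write $|\phi|$ for the number of clauses and $[n]$ for $\{1,\dots,n\}$. Logarithms are binary. The treewidth and the pathwidth $\pw(\phi)$ of a formula are those of its \emph{primal graph}, in which two variables are adjacent if they share a clause.

\subsection{Length and Space}
A \emph{refutation} of $\psi$ is a sequence $M_0,\dots,M_T$ of sets of clauses, called \emph{configurations}, such that $M_0=\emptyset$ and $M_T$ contains the empty clause. For each $s<T$ we require $M_{s+1}\subseteq M_s\cup\{C\}$, where $C$
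\begin{enumerate}
\item is a clause of $\psi$, or
\item contains a clause of $M_s$, or
\item contains $A\cup B$ for two clauses $A\cup\{p\}$ and $B\cup\{\neg p\}$ of $M_s$.
\end{enumerate}
The \emph{length} is $T$ and the \emph{space} is $\max_s|M_s|$. Deletions are free, and input clauses may be reloaded at any time.

Suppose we set some variables to constants and replace the others by literals of distinct variables. Removing the satisfied clauses from each $M_s$ and substituting in the remaining ones gives a refutation of the substituted formula, with the same time steps. If the pivot $p$ is set to a constant, the third rule turns into the second.

\subsection{Depth}
The following game is played on an unsatisfiable set of constraints, which may be clauses or equations. \emph{Prover} asks for the values of variables, one at a time, and \emph{Adversary} answers. Prover wins once all variables of some constraint have values and these violate it. The \emph{depth} is the least number of questions with which she can force a win. Thus, if the depth is $d$, Adversary has a deterministic strategy that survives any $d-1$ questions.

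Resolving along Prover's decision tree turns a strategy with $q$ questions into a refutation of length at most $2^{q+1}$ and space at most $q+2$. In the same way, if she can find a falsified available clause with $q$ questions after starting from the assignment that falsifies a clause $K$, then $K$ can be derived in $2^{q+1}$ steps.

\section{A Treewidth-Aware Encoding that Hides Variables}\label{sec:enc}

Let $\phi$ be an unsatisfiable $3$-\Lang{cnf} in which every variable occurs in at most $\Delta\geq2$ clauses, and let $w\geq2$. Substituting sums of $w$ bits directly would produce $2^{\Omega(w)}$ clauses. Naming the sums by auxiliary variables would allow a solver to work with those names. We avoid both problems in three steps. All arithmetic is over $\FF$.

\subsection{From Clauses to Equations}
For a clause of $\phi$, let $f_1,f_2,f_3$ be the polynomials of the form $z$ or $z+1$ that equal $1$ when the respective literal is false. Missing literals get the constant $1$. With a fresh variable $u$, we replace the clause by
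\[
f_1f_2+u=0\qquad\text{and}\qquad uf_3=0 .
\]
We pad the equations with fresh dummy variables. Each equation $e$ then has an ordered triple $(z_a,z_b,z_c)$ of distinct variables and the form $p_e=0$, where the only possible monomial of $p_e$ of degree above one is $z_az_b$. Call the resulting system $F$ and its variables $z_1,\dots,z_n$. Every variable occurs in at most $\Delta$ equations.

A Prover for $F$ yields one for $\phi$: she takes dummies to be $0$ and computes $u=f_1f_2$ with at most two questions. Only an equation $uf_3=0$ can then be violated, and this exhibits a falsified clause. Hence
\begin{equation}\label{eq:depth}
\depth(F)\geq\depth(\phi)/2 .
\end{equation}

\subsection{From Equations to Grids}
For every $i\in[n]$ we introduce \emph{shares} $x_{i,1},\dots,x_{i,w}$, which represent $z_i=\sum_jx_{i,j}$. For every equation $e$ with variables $(z_a,z_b,z_c)$ we take a separate $w\times2w$ grid. Its rows are named $(a,1),\dots,(a,w)$ and its columns are named $(b,1),\dots,(b,w),(c,1),\dots,(c,w)$. Each grid edge $f$ carries a variable $y_f$.

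Expand $p_e$ in terms of the shares and distribute the monomials over the vertices of the grid:
\begin{itemize}
\item $x_{a,j}x_{b,j'}$ goes to the crossing of row $(a,j)$ and column $(b,j')$;
\item $x_{i,j}$ goes to the first vertex of the row or column $(i,j)$;
\item the constant term goes to a corner.
\end{itemize}
Let $q_v$ be the sum of the monomials at the vertex $v$. The system $G$ has, for every vertex $v$ of every grid, the equation
\begin{equation}\label{eq:vertex}
q_v+\sum_{f\ni v}y_f=0 .
\end{equation}
Its variables are the at most four edges at $v$ and the two shares that name the row and the column of $v$. Each edge occurs in two equations, so \emph{the left-hand sides in the grid of $e$ sum to $p_e$}. In particular, $G$ is unsatisfiable. Let $\cnf(G)$ contain, for every assignment to the variables of an equation~\eqref{eq:vertex} that violates it, the clause on these variables that excludes this assignment.

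Every variable of $G$ lies on exactly one \emph{line} $(i,j)\in[n]\times[w]$. The line $(i,j)$ consists of the share $x_{i,j}$ and the edges of all rows and columns named $(i,j)$; see Figure~\ref{fig:grid}. For a clause $C$, let $\lines(C)$ be the set of lines of its variables.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.6]
\draw[gray!60] (0,0) grid (7,3);
\draw[line width=1.8pt] (0,2)--(7,2);
\draw[line width=1.8pt] (2,0)--(2,3);
\draw[line width=1.8pt] (5,0)--(5,3);
\fill (2,2) circle (6pt);
\node[left] at (0,2) {$(a,r_a)$};
\node[above] at (2,3) {$(b,r_b)$};
\node[above] at (5,3) {$(c,r_c)$};
\end{tikzpicture}
\caption{The grid of an equation for $w=4$. One line for each of its three variables forms a tree. The marked crossing is the root used in Section~\ref{sec:restr}.}\label{fig:grid}
\end{figure}

\subsection{The Full Encoding}
Finally, we replace every variable $u$ of $G$ by the sum $u'+u''$ of two \emph{copies}. We write each equation as a \Lang{cnf} as before, with one clause per violating assignment to the at most twelve copies. The result is $\phi^{[w]}$.

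\begin{lemma}\label{lem:upper}
The formula $\psi=\phi^{[w]}$ is an unsatisfiable $12$-\Lang{cnf} with $\Theta(|\phi|w^2)$ variables and clauses. Moreover:
\begin{enumerate}
\item $\pw(\psi)=O(w(\pw(\phi)+1))$, and likewise for treewidth;
\item $\depth(\psi)=O(w\depth(\phi))$;
\item if $\phi$ has a refutation of length $L$ whose clauses have at most three literals, then $\psi$ has a refutation of length $L\cdot2^{O(w)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The size is immediate. For the first item, take a decomposition of $\phi$ and replace each variable by the copies of its shares. For each clause, replace a bag that contains its variables by a path of duplicates of this bag. Add the copies of the shares of the clause's fresh variables to these duplicates, and sweep through its two grids column by column. Each duplicate receives the copies of the $O(w)$ edges that meet one column.

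For the other items, suppose Prover knows the shares of the variables of a clause of $\phi$, and their sums falsify it. We claim that $O(w)$ more questions find a falsified clause of $\psi$. She first asks for the shares of the clause's fresh variables and obtains an equation $e$ with $p_e\neq0$. She then maintains a rectangle in the grid of $e$ such that all edges leaving it are known and the sum of its equations is violated. Initially this is the whole grid. She halves its longer side by asking for the edges between the two halves, one of which inherits the property. The costs decrease geometrically and she ends at a single vertex, which proves the claim.

The second item follows by simulating each question about $\phi$ with $2w$ questions. For the third, let $C^*$ be the set of clauses that exclude the assignments to the copies of the shares of $C$ whose sums falsify $C$. We derive $C^*$ for each clause $C$ of the given refutation. It has at most $2^{6w}$ members. Each member is derived in $2^{O(w)}$ steps, by the claim if $C$ is an input clause, and otherwise by asking for the shares of the pivot, if there is one.
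\end{proof}

The second item gives the upper bound in Theorem~\ref{thm:lift}.

\section{Lower Bounds for Refutations in Bounded Space}\label{sec:lb}

Call $i,i'\in[n]$ \emph{adjacent} if $z_i$ and $z_{i'}$ share an equation of $F$. For $X\subseteq[n]$, let $X^+$ consist of $X$ and all indices adjacent to it. Then $|X^+|\leq D|X|$ for $D=2\Delta+1$. We set
\[
\kappa=\frac{w}{33\cdot2^D},\qquad m=\big\lfloor2^{\kappa/8}\big\rfloor,\qquad
g=\Big\lfloor\frac{\depth(F)-1}{D^3}\Big\rfloor,\qquad R=\lfloor g/4\rfloor .
\]

\begin{proposition}\label{prop:main}
If $\kappa\geq16$ and $g\geq1$, then $\phi^{[w]}$ has no refutation of space at most $m$ and length at most $m^R$.
\end{proposition}

For fixed $\Delta$ and large $w$ and $\depth(\phi)$, we have $m=2^{\Omega(w)}$ and, by~\eqref{eq:depth}, $R=\Omega(\depth(\phi))$. So the proposition completes the proof of Theorem~\ref{thm:lift}. For the rest of this section we assume that such a refutation exists. By repeating its last configuration, we may assume that its length is exactly $m^R$.

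\subsection{Windows and Traces}
The time interval $[0,m^R]$ is a \emph{window}. A window of length greater than one is divided into $m$ consecutive \emph{subwindows} of equal length, which are windows again. Its \emph{list} contains, for each subwindow in temporal order, the clauses of the configuration at the subwindow's right end, in some fixed order. An \emph{entry} of the list is such a clause together with its subwindow. A list has at most $m^2$ entries.

A \emph{trace} starts in the window $[0,m^R]$. In each step it picks an entry of the current list, and then either stays in the current window or descends to the subwindow of that entry. There are at most $(2m^2)^\ell$ traces of length $\ell$.

\begin{lemma}\label{lem:narrow}
There is a refutation $M_0,\dots,M_{m^R}$ of $\cnf(G)$ such that, for all $\ell$, the clauses on any trace of length $\ell$ contain at most $\kappa\ell$ variables in total.
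\end{lemma}
\begin{proof}
For each variable $u$ of $G$, independently choose one of its two copies and a bit $\sigma$ uniformly at random. Set this copy to $\sigma$ and replace the other by the literal $u+\sigma$. Every clause of $\phi^{[w]}$ becomes satisfied or turns into a clause of $\cnf(G)$, so we obtain a refutation of $\cnf(G)$.

Fix a trace of length $\ell$ in the original refutation that involves copies of more than $\kappa\ell$ variables of $G$. For each of these variables, pick one literal on the trace. These literals become true independently with probability $1/4$. So the probability that no clause of the trace is satisfied is at most $(3/4)^{\kappa\ell}$. As $\kappa\geq16$, we have
\[
2m^2(3/4)^\kappa\leq2^{1+\kappa/4-0.415\kappa}<1/3 .
\]
By a union bound over all traces, with probability at least $1-\sum_{\ell\geq1}3^{-\ell}>0$ every such trace contains a satisfied clause. Each trace of the new refutation comes from a trace of the old one without satisfied clauses, and the lemma follows.
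\end{proof}

From now on we work with this refutation of $\cnf(G)$.

\subsection{Restrictions and Re-routing}\label{sec:restr}
A \emph{labeling} $r\in[w]^n$ \emph{selects} the lines $(i,r_i)$. In the grid of an equation with variables $(z_a,z_b,z_c)$, the selected row and the two selected columns form a tree. Its \emph{root} is the crossing of $(a,r_a)$ and $(b,r_b)$.

An assignment $\beta$ to the variables of $G$ is \emph{$r$-good} if it satisfies~\eqref{eq:vertex} at all vertices other than the roots. Such assignments exist for any values of the shares, since grids are connected. If the shares of an $r$-good assignment have the sums $z\in\FF^n$, then the root of $e$ is violated if and only if $p_e(z)\neq0$.

\begin{lemma}\label{lem:family}
Let $\beta$ be $r$-good. For every $z\in\FF^n$ there is exactly one $r$-good assignment with sums $z$ that agrees with $\beta$ outside the selected lines. Its values on the grid of an equation depend only on the three coordinates of $z$ in that equation.
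\end{lemma}
\begin{proof}
The value $z_i$ determines the share $x_{i,r_i}$. The equations of vertices outside the trees contain no variable on a selected line, so they remain satisfied. In each tree, the equations of the non-root vertices determine the tree edges uniquely, from the leaves towards the root.
\end{proof}

A \emph{restriction} $\rho$ consists of a labeling $r$ and one such family of assignments. We write $\rho(z)$ for the member with sums $z$. A restriction is determined by its labeling and any one of its members. Let $\mathcal R$ be the finite, non-empty set of all restrictions.

A clause $C$ \emph{touches} $i$ if $(i,r_i)\in\lines(C)$. Let $\tau_\rho(C)$ be the set of indices it touches. By Lemma~\ref{lem:family},
\begin{equation}\label{eq:local}
\text{the truth value of $C$ under $\rho(z)$ depends only on $z$ restricted to $\tau_\rho(C)^+$.}
\end{equation}
We say that $z$ \emph{respects} $X\subseteq[n]$ if it satisfies every equation of $F$ that has a variable with index in $X$. This depends only on $z$ restricted to $X^+$. The next lemma says that we may move the selected lines of $X$ as long as $X$ is respected.

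\begin{lemma}[Re-routing]\label{lem:reroute}
Let $\rho$ be a restriction with labeling $r$, let $z^*$ respect $X$, and let $r'$ agree with $r$ outside $X$. There is a unique restriction $\rho'$ with labeling $r'$ such that
\[
\rho'(z)=\rho(z)\quad\text{for all $z$ that agree with $z^*$ on $X^+$.}
\]
Moreover, $\rho$ is determined by $\rho'$, the set $X$, the values of $z^*$ on $X^+$, and the values of $r$ on $X$.
\end{lemma}
\begin{proof}
Let $z$ agree with $z^*$ on $X^+$. Then $\rho(z)$ satisfies the entire grid of every equation that meets $X$. All other grids have the same root under $r$ and $r'$. Hence $\rho(z)$ is $r'$-good. In particular, there is a unique restriction $\rho'$ with labeling $r'$ and $\rho'(z^*)=\rho(z^*)$.

By Lemma~\ref{lem:family}, the assignments $\rho(z)$ and $\rho(z^*)$ agree on the shares of $X$ and on the grids of all equations that meet $X$. So they differ only on lines $(i,r_i)=(i,r'_i)$ with $i\notin X$. The uniqueness in Lemma~\ref{lem:family}, applied to $r'$, gives $\rho(z)=\rho'(z)$. For the last statement, apply the first one with the roles of $\rho$ and $\rho'$ exchanged.
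\end{proof}

\subsection{Searching the Refutation}
Fix a deterministic strategy of Adversary for $F$ that survives $D^3g\leq\depth(F)-1$ questions. Given a restriction $\rho$, we run a search that maintains
\begin{itemize}
\item a window, initially $[0,m^R]$;
\item a set $Q\subseteq[n]$ of \emph{open} indices and an assignment $\zeta$ to $Q^+$, both initially empty;
\item a set $\Lambda$ of lines, initially empty, and two counters $t=h=0$.
\end{itemize}
To \emph{open} some indices, we add them to $Q$ and ask Adversary for the missing values on $Q^+$ in increasing order. As long as at most $D^3g$ questions have been asked, every extension of $\zeta$ respects $Q$.

A clause $C$ is
\begin{itemize}
\item \emph{live} if there is a \emph{witness} $z$ that extends $\zeta$ and respects $\tau_\rho(C)$ such that $\rho(z)$ falsifies $C$;
\item \emph{settled} if $\tau_\rho(C)\subseteq Q$ and $\rho(z)$ falsifies $C$ for some $z$ that extends $\zeta$.
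\end{itemize}
In the second case, $\rho(z)$ falsifies $C$ for all extensions $z$ of $\zeta$, by~\eqref{eq:local}. A clause is settled if and only if it is live and $\tau_\rho(C)\subseteq Q$. When further indices are opened, settled clauses remain settled, and clauses that are not live do not become live.

While the window has length greater than one and $t+h<g$, the search performs one of the following steps.
\begin{description}
\item[Heavy step.] Suppose there are an index $i\notin Q$ and a clause $K$ in the current list such that $\Lambda\cup\lines(K)$ contains more than $w/2$ lines of the form $(i,j)$. Take the first such pair, add $\lines(K)$ to $\Lambda$, increase $h$ by one, and open $i$.
\item[Regular step.] Otherwise, take the first entry of the list whose clause $C$ is live. Add $\lines(C)$ to $\Lambda$ and let $X=\tau_\rho(C)\setminus Q$. If $X=\emptyset$, descend to the subwindow of the entry. If $X\neq\emptyset$, increase $t$ by $|X|$ and open all indices in $X^{++}=(X^+)^+$.
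\end{description}
In a step that makes $t+h\geq g$, we omit the opening. The search therefore asks at most $D^3(g-1)$ questions. Every step descends or increases $t+h$, so the search ends.

The search maintains the following invariant for its window $[s,s']$:
\begin{equation}\label{eq:inv}
\text{$M_s$ contains no live clause, and $M_{s'}$ contains a settled clause.}
\end{equation}
Initially, $M_0$ is empty and the empty clause is settled. Opening indices preserves the invariant. When we descend, $C$ is settled and no earlier entry is live, so~\eqref{eq:inv} holds for the subwindow. The invariant also ensures that a regular step always finds a live entry.

\begin{lemma}\label{lem:long}
For every restriction, the search ends with $t+h\geq g$.
\end{lemma}
\begin{proof}
Otherwise it ends with a window $[s,s+1]$ that satisfies~\eqref{eq:inv}. Let $C\in M_{s+1}$ be settled. Then $C\notin M_s$, so $C$ was obtained by one of the three rules.

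Suppose $C$ is a clause of $\cnf(G)$, belonging to a vertex $v$ in the grid of an equation $e$ with variables $(z_a,z_b,z_c)$. For $z$ extending $\zeta$, the $r$-good assignment $\rho(z)$ falsifies $C$. So $v$ is the root and $p_e(z)\neq0$. But $C$ contains a horizontal edge at the root, which lies on the line $(a,r_a)$. Hence $a\in Q$, and $z$ satisfies $e$, a contradiction.

If $C$ contains a clause of $M_s$, then that clause is settled, contradicting~\eqref{eq:inv}. Finally, let $C\supseteq A\cup B$ with $A\cup\{p\}$ and $B\cup\{\neg p\}$ in $M_s$, and let $p$ lie on the line $(i,j)$. We open $i$, which costs at most $D$ more questions and stays within Adversary's budget. Now both premises touch only open indices. One of them is falsified by $\rho(z)$ for the extensions $z$ of $\zeta$. It is thus settled, and was live before, again contradicting~\eqref{eq:inv}.
\end{proof}

\begin{lemma}\label{lem:few}
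At the end of the search we have $t\geq1$ and $|\Lambda|\leq2\kappa t$.
\end{lemma}
\begin{proof}
The entries used in the steps form a trace. Its length satisfies $\ell\leq R+t+h$, and $R\leq g/4\leq(t+h)/4$ by Lemma~\ref{lem:long}. So $\ell\leq\frac54(t+h)$. Lemma~\ref{lem:narrow} gives $|\Lambda|\leq\kappa\ell$. The heavy steps concern distinct indices, so $hw/2\leq|\Lambda|$. Since $\kappa\leq w/8$, we get $h\leq\ell/4\leq\frac5{16}(t+h)$, that is, $h\leq\frac5{11}t$. It follows that $\ell\leq\frac{20}{11}t\leq2t$. Also $t\geq1$, because $t+h\geq g\geq1$.
\end{proof}

\subsection{Counting the Restrictions}
Lemma~\ref{lem:few} says that, for \emph{every} restriction, a fraction of at least $1/(2\kappa)$ of the lines in $\Lambda$ is selected. Only a $1/w$ fraction of all lines is selected, and we now turn this discrepancy into a contradiction. Let $\mathcal R_t$ be the set of restrictions for which the search ends with the counter value $t$.

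\begin{lemma}\label{lem:count}
For all $t\geq1$ we have $|\mathcal R_t|\leq3^{-t}|\mathcal R|$.
\end{lemma}
\begin{proof}
Fix $\rho\in\mathcal R_t$ with labeling $r$, and number the regular steps of its search by $1,\dots,J$. Let $Q_j$ and $\zeta_j$ be the state before step $j$. Let $C_j$ and $X_j$ be the clause and the set of that step, and let $z^j$ be the lexicographically first witness for $C_j$. Then $z^j$ extends $\zeta_j$ and respects $X_j$, and $\sum_j|X_j|=t$. For $j<j'$, the set $X_{j'}$ avoids $X_j^{++}\subseteq Q_{j'}$. Hence \emph{the sets $X_j^+$ are pairwise disjoint}.

For every $j$ and $i\in X_j$, choose a new label $r'_i$ such that the line $(i,r'_i)$ is not in $\Lambda$ immediately after step $j$. No heavy step was possible at that point and $i\notin Q_j$, so there are at least $w/2$ choices. In total there are at least $(w/2)^t$ choices. By construction,
\begin{equation}\label{eq:avoid}
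(i,r'_i)\notin\lines(C_j)\qquad\text{for all $j\leq j'$ and $i\in X_{j'}$.}
\end{equation}
Put $\rho_{J+1}=\rho$. For $j=J,\dots,1$, obtain $\rho_j$ from $\rho_{j+1}$ by Lemma~\ref{lem:reroute}, applied to $X_j$, the assignment $z^j$, and the new labels on $X_j$. So $\rho_j$ uses the new labels on $Y_j=X_j\cup\dots\cup X_J$ and the old labels elsewhere.

\begin{claim}\label{claim:find}
The entry chosen in step $j$ is the first entry of its list that is settled with respect to $\rho_j$, $Q_j$, and $\zeta_j$.
\end{claim}
\begin{proof}
Choose $z$ that extends $\zeta_j$ and agrees with $z^{j'}$ on $X_{j'}^+$ for all $j'\geq j$. This is possible because these sets are disjoint and all these witnesses extend $\zeta_j$. Then $z$ respects $Q_j\cup Y_j$, and Lemma~\ref{lem:reroute} gives
\[
\rho_j(z)=\rho_{j+1}(z)=\dots=\rho(z).
\]

We have $\tau_\rho(C_j)\subseteq Q_j\cup X_j$, and $z$ agrees with $z^j$ on $(Q_j\cup X_j)^+$. By~\eqref{eq:local}, the assignment $\rho(z)=\rho_j(z)$ falsifies $C_j$. Under $\rho_j$, the clause $C_j$ touches no index of $Y_j$ by~\eqref{eq:avoid}, and the other labels are unchanged. So $\tau_{\rho_j}(C_j)\subseteq Q_j$, and $C_j$ is settled with respect to $\rho_j$.

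Conversely, let $K$ be settled with respect to $\rho_j$. Then $\rho(z)=\rho_j(z)$ falsifies $K$. Moreover, $\tau_\rho(K)\subseteq\tau_{\rho_j}(K)\cup Y_j\subseteq Q_j\cup Y_j$, and $z$ respects this set. So $K$ was live in step $j$ of the search for $\rho$, and it does not precede the chosen entry.
\end{proof}

We encode $\rho$, together with the choice of new labels, by three items:
\begin{enumerate}
\item the restriction $\rho_1$;
\item the positions of the $t$ lines $(i,r_i)$ with $i\in Y_1$ in the final set $\Lambda$, where $\Lambda$ is ordered by insertion and ties are broken lexicographically; we call these lines \emph{marked};
\item the values of $z^j$ on $X_j^+$ for $j=1,\dots,J$, concatenated and padded to $Dt$ bits.
\end{enumerate}
By Lemma~\ref{lem:few}, the second item is a $t$-element subset of $[\lfloor2\kappa t\rfloor]$.

To decode, we replay the search. Heavy steps, and the decision to take one, depend only on the window, $Q$, and $\Lambda$. So they can be replayed without knowing $\rho$. At the regular step $j$, we know $\rho_j$, $Q_j$, and $\zeta_j$ by induction, and Claim~\ref{claim:find} identifies the entry of $C_j$. We add its lines to $\Lambda$. The marked lines of $C_j$ whose index is not in $Q_j$ are exactly the lines $(i,r_i)$ with $i\in X_j$. This reveals $X_j$ and its old labels. We read the next $|X_j^+|$ bits and recover $\rho_{j+1}$ by Lemma~\ref{lem:reroute}. Since Adversary is deterministic, we can then complete the step. Once $t$ indices have been restored, we have recovered $\rho$, and the new labels can be read off $\rho_1$.

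The encoding is thus injective, and
\[
|\mathcal R_t|\,(w/2)^t\leq|\mathcal R|\binom{\lfloor2\kappa t\rfloor}{t}2^{Dt}\leq|\mathcal R|\,(2\mathrm e\kappa\,2^D)^t .
\]
The lemma follows from $4\mathrm e\kappa2^D/w=4\mathrm e/33<1/3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemma~\ref{lem:few}, the sets $\mathcal R_t$ with $t\geq1$ cover $\mathcal R$. Lemma~\ref{lem:count} yields $|\mathcal R|\leq|\mathcal R|/2$, a contradiction.
\end{proof}

\section{From Depth to Trade-offs}\label{sec:apps}

It remains to apply the Lifting Theorem to formulas that have short refutations but large depth.

\subsection{Chains}
\begin{proof}[Proof of Theorem~\ref{thm:tw}]
The chain on $n$ variables has pathwidth one, and every variable occurs in two clauses. Each of its $n+1$ clauses is the only falsified clause for some assignment. So Prover's decision tree has at least $n+1$ leaves, and the depth is at least $\log(n+1)$.

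By Lemma~\ref{lem:upper}, there are constants $c_1,c_2\geq1$ such that $\phi_{\mathrm{chain}}^{[w]}$ has pathwidth at most $c_1w$, and at most $c_2nw^2$ variables and clauses. Put $w=\lfloor k/c_1\rfloor$ and $n=\lfloor N/(c_2w^2)\rfloor$. From $N\geq k^3$ we get $n\geq\lfloor N^{1/3}/c_2\rfloor$. For large $k$, this gives $w=\Omega(k)$ and depth $\Omega(\log N)$. Theorem~\ref{thm:lift} now proves the claim, after decreasing $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cdcl}]
A clause that follows by unit propagation can be derived by resolving the conflicting clause with the reasons of the propagations in reverse order. This takes $O(N)$ steps and space for $O(1)$ additional clauses, as input clauses can be reloaded. A run that stores at most $S$ learned clauses and learns $L\geq1$ in total thus gives a refutation of space $S+O(1)$ and length $O(NL)$. Apply Theorem~\ref{thm:tw}.
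\end{proof}

\subsection{Pebbling Formulas}
In the pebble game on a directed acyclic graph, a pebble may be placed on a vertex whose predecessors all carry pebbles, and pebbles may be removed at any time.

\begin{fact}[\cite{PTC}]\label{fact:ptc}
For infinitely many $n$ there is a directed acyclic graph with $n$ vertices and in-degree at most two that has a target vertex $o$ such that placing a pebble on $o$ requires $\Omega(n/\log n)$ pebbles.
\end{fact}

We may assume that the out-degree is also at most two. To see this, replace the outgoing edges of each vertex by a binary tree rooted at that vertex, which keeps the size linear. A pebbling of the new graph gives one of the old graph with no more pebbles: regard a vertex as pebbled whenever its tree holds a pebble.

The \emph{pebbling formula} $\phi_{\mathrm{peb}}$ has the clause $(\neg z_o)$ and, for each vertex $v$, the clause $z_v\vee\bigvee_{u\to v}\neg z_u$. It is a $3$-\Lang{cnf} in which every variable occurs at most four times. The following lemma is known~\cite{Urq}; we include its short proof.

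\begin{lemma}\label{lem:peb}
The target can be pebbled with $\depth(\phi_{\mathrm{peb}})+1$ pebbles.
\end{lemma}
\begin{proof}
Consider a position in which the vertices in $A$ were answered true, those in $B$ were answered false, and Prover can win with $q$ more questions. We show by induction on $q$ that, given free pebbles on $A$, some vertex of $B\cup\{o\}$ can be pebbled with $q+1$ further pebbles. If she has already won, then $o\in A$ or some $v\in B$ has all its predecessors in $A$, and one pebble suffices.

Otherwise she asks for some $z_u$. By induction for the answer false, $q$ pebbles suffice to reach a vertex of $B\cup\{o,u\}$. If this vertex is $u$, we leave one pebble on it and use the induction hypothesis for the answer true.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By Fact~\ref{fact:ptc} and Lemma~\ref{lem:peb}, the formula $\phi_{\mathrm{peb}}$ has $\Theta(n)$ clauses and depth $\Omega(n/\log n)$. Deriving the unit clauses $(z_v)$ in topological order refutes it in $O(n)$ steps, using clauses with at most three literals.

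Let $\varepsilon$ be the constant of Theorem~\ref{thm:lift} for $\Delta=4$, and let $w=\lceil(2c/\varepsilon)\log n\rceil$. Then $\phi_{\mathrm{peb}}^{[w]}$ has $N=\Theta(n\log^2n)$ variables and $O(N)$ clauses, where the constants may depend on $c$. By Lemma~\ref{lem:upper}, it has a refutation of length $n2^{O(w)}=N^{O(c)}$. For large $n$ we have $N^c\leq n^{2c}\leq2^{\varepsilon w}$. So every refutation in space $N^c$ has length $2^{\Omega(wn/\log n)}=2^{\Omega(n)}=2^{\Omega(N/\log^2N)}$.
\end{proof}

\section{Conclusion and Further Research}

A treewidth-aware encoding guarantees that a short refutation exists. We have shown that a resolution-based solver can, in the worst case, use this guarantee only if it has memory exponential in the treewidth, as the dynamic program does. With less memory, the exponent of recursive branching is optimal up to a constant factor. Table~\ref{tab} summarizes the bounds.

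\begin{table}[ht]
\centering
\caption{Worst-case length of resolution refutations for formulas with $N$ variables. In the upper part, $k$ is large, $N\geq k^3$, and the space bound is large enough for Fact~\ref{fact:rc}.}\label{tab}
\smallskip
\begin{tabular}{llll}
\toprule
\emph{Formulas} & \emph{Space} & \emph{Length} & \emph{Reference}\\
\midrule
treewidth $k$ & $2^{O(k)}N$ & $2^{O(k)}N$ & Fact~\ref{fact:dp}\\
treewidth $k$ & $2^{\varepsilon k}$ & $N^{\Theta(k)}$ & Theorem~\ref{thm:tw}, Fact~\ref{fact:rc}\\[1ex]
refutable in length $N^{O(c)}$ & $N^c$ & $2^{\Omega(N/\log^2N)}$ & Theorem~\ref{thm:exp}\\
$\phi^{[w]}$ with $\depth(\phi)=d$ & $O(wd)$ up to $2^{\varepsilon w}$ & $2^{\Theta(wd)}$ & Theorem~\ref{thm:lift}\\
\bottomrule
\end{tabular}
\end{table}

Three questions remain. First, our constant $\varepsilon$ is small, and we do not know whether a bound of $N^{\Omega(k)}$ persists for space $2^{(1-\delta)k}$ with any fixed $\delta>0$. Second, the search relies on the fact that one falsified clause certifies that a configuration is false. Extending the Lifting Theorem to polynomial calculus would need a substitute for this property. Third, the bounds do not apply to solvers that introduce new variables, since these can name the hidden sums. It would be valuable to know whether some formulas of small treewidth remain hard in bounded memory when new variables may be defined locally, within the bags of a tree decomposition.

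\begin{thebibliography}{99}\small

\bibitem{AR} M. Alekhnovich and A. Razborov. Satisfiability, branch-width and Tseitin tautologies. \emph{Computational Complexity} 20(4), 2011.

\bibitem{ACLPT} E. Allender, S. Chen, T. Lou, P. Papakonstantinou, and B. Tang. Width-parametrized SAT: Time--space tradeoffs. \emph{Theory of Computing} 10, 2014.

\bibitem{BH} M. Bannach and M. Hecher. Structure-guided automated reasoning. arXiv preprint, December 2023.

\bibitem{BBI} P. Beame, C. Beck, and R. Impagliazzo. Time-space trade-offs in resolution: Superpolynomial lower bounds for superlinear space. \emph{SIAM Journal on Computing} 45(4), 2016.

\bibitem{BNT} C. Beck, J. Nordstr\"om, and B. Tang. Some trade-off results for polynomial calculus. STOC 2013.

\bibitem{BN} E. Ben-Sasson and J. Nordstr\"om. Understanding space in proof complexity: Separations and trade-offs via substitutions. ICS 2011.

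\bibitem{CL} S. Cai and Z. Li. Short resolution refutations for CNFs with bounded weighted incidence treewidth. arXiv:2610.02047, 2026.

\bibitem{Dar} A. Darwiche. Recursive conditioning. \emph{Artificial Intelligence} 126, 2001.

\bibitem{DR} R. Dechter and I. Rish. Directional resolution: The Davis--Putnam procedure, revisited. KR 1994.

\bibitem{GMRS} M. G\"o\"os, G. Maystre, K. Risse, and D. Sokolov. Supercritical tradeoffs for monotone circuits. STOC 2025.

\bibitem{Has86} J. H\aa stad. Almost optimal lower bounds for small depth circuits. STOC 1986.

\bibitem{Has21} J. H\aa stad. On small-depth Frege proofs for Tseitin for grids. \emph{Journal of the ACM} 68(1), 2021.

\bibitem{ISW} Y. Ishai, A. Sahai, and D. Wagner. Private circuits: Securing hardware against probing attacks. CRYPTO 2003.

\bibitem{LPSXZ} D. Lokshtanov, F. Panolan, S. Saurabh, J. Xue, and M. Zehavi. Fine-grained bounds for Courcelle's theorem. arXiv:2607.02033, 2026.

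\bibitem{MIT} MIT Hardness Group, J. Brunner, E. D. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li, and J. Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.

\bibitem{PTC} W. J. Paul, R. E. Tarjan, and J. R. Celoni. Space bounds for a game on graphs. \emph{Mathematical Systems Theory} 10, 1977.

\bibitem{PW} M. Pilipczuk and M. Wrochna. On space efficiency of algorithms working on structural decompositions of graphs. \emph{ACM Transactions on Computation Theory} 9(4), 2018.

\bibitem{RM} R. Raz and P. McKenzie. Separation of the monotone NC hierarchy. \emph{Combinatorica} 19(3), 1999.

\bibitem{Raz95} A. Razborov. Bounded arithmetic and lower bounds in Boolean complexity. In \emph{Feasible Mathematics II}, 1995.

\bibitem{Raz16} A. Razborov. A new kind of tradeoffs in propositional proof complexity. \emph{Journal of the ACM} 63(2), 2016.

\bibitem{RFJNP} S. F. de Rezende, N. Fleming, D. A. Janett, J. Nordstr\"om, and S. Pang. Truly supercritical trade-offs for resolution, cutting planes, monotone circuits, and Weisfeiler--Leman. STOC 2025.

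\bibitem{Urq} A. Urquhart. The depth of resolution proofs. \emph{Studia Logica} 99, 2011.

\end{thebibliography}

\end{document}
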